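\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cd}{c_{\mathrm{d}}}
\newcommand{\wnl}{\omega_{\mathrm{nl}}}
\newcommand{\As}{A_{\mathrm{source}}}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\sech}{sech}

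\begin{document}

\title{Nonlinear stability of source defects under nonlocalized perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Source defects are time-periodic solutions that emit wave trains of a selected wavenumber. Their nonlinear stability is known for localized perturbations. We remove the localization assumption, both for the complex Ginzburg-Landau equation and for general reaction-diffusion systems. Only the amplitude perturbation and the gradient of the phase perturbation have to be small, in the supremum norm. The phase may therefore be unbounded, and the wavenumber at infinity may differ from the selected one. The solution stays close to a modulated source for all time and converges exponentially to a translate of the source inside a cone. We characterize the data for which the modulated perturbation decays uniformly, and we obtain the optimal rate $t^{-1/2}$ when the initial phase is bounded. The main tool is an approximate two-point comparison principle for the phase. It also shows that diffusively stable wave trains are stable under wavenumber offsets.
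\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the stability of source defects in the complex cubic-quintic Ginzburg-Landau (qCGL) equation
\begin{equation}\label{qCGL}
A_t=(1+\rmi\alpha)A_{xx}+A-(1+\rmi\beta)A|A|^2+(\gamma_1+\rmi\gamma_2)A|A|^4
\end{equation}
and, more generally, in reaction-diffusion systems
\begin{equation}\label{RD}
u_t=Du_{xx}+\cd u_x+f(u),\qquad x\in\R,\quad t\ge0,\quad u\in\R^n .
\end{equation}
Here $f$ is smooth, $D+D^T$ is positive definite, and the frame moves with the speed $\cd$ of the defect.

Wave trains are solutions $U(kx-\omega t)$ with a periodic profile. They come in families along which $\omega=\wnl(k)$, and $\wnl'(k)$ is called the group velocity. A source is a time-periodic solution $\bar u(x,t)$ that converges as $x\to\pm\infty$ to wave trains with group velocities $c_-<0<c_+$. Generically, sources exist only for isolated values of the asymptotic wavenumbers \cite{SS}. For \eqref{qCGL} with small $\gamma_1,\gamma_2$, standing sources $\As=r(x)\rme^{\rmi\varphi(x)-\rmi\omega_0t}$ were constructed in \cite{Doe,SS}.

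Beck, Nguyen, Sandstede and Zumbrun \cite[Theorem 1.1]{BNSZ14} proved that spectrally stable sources of \eqref{qCGL} are nonlinearly stable. Their perturbations are small in $C^3$ after multiplication by $\rme^{x^2/M_0}$. The solution then approaches a modulated source, with an error bounded by two moving Gaussians of height $t^{-1/2+\kappa}$ for any $\kappa>0$. In \cite{BNSZ18} the same authors treated \eqref{RD} with diagonal $D$ and removed the loss $\kappa$. They again assume Gaussian localization, and remark that exponential or algebraic localization can be handled as well. Avery, Carter and de Rijk \cite{ACdR} recently developed a different approach to such problems for pushed pattern-forming fronts, also for localized perturbations.

A localized perturbation leaves the wavenumber at infinity unchanged. These results therefore do not show that a source imposes its wavenumber on a medium that starts with a different one. The obstacle is already present for wave trains. Their stability is known under phase offsets \cite{SSSU,JNRZ,IS}, under small bounded perturbations \cite{HdRS,dR}, and under large bounded phase modulations \cite{AdR}. Stability under wavenumber offsets is posed as an open question in \cite[\S1]{AdR}. Such offsets are understood for the real Ginzburg-Landau equation \cite{BK,GM}, and for \eqref{RD} on long but finite time intervals or near weak viscous shocks \cite{DSSS}.

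Our goal is to prove nonlinear stability of sources under the usual spectral assumptions, with no condition at infinity on the perturbation. We state the result in \S\ref{S:main} and explain the method in \S\ref{S:frame}. The proof occupies \S\ref{S:prelim}--\S\ref{S:source}.

\subsection{Main result: nonlinear stability}\label{S:main}

Write $\|\cdot\|$ for the norm of $L^\infty(\R)$. We consider initial data
\begin{equation}\label{data}
u(x,0)=\bar u(x,\phi_0(x))+v_0(x),\qquad \epsilon:=\|\phi_0'\|+\|v_0\|,
\end{equation}
where $\phi_0$ is Lipschitz. Translating $\bar u$ in time, we may assume that $\phi_0(0)=0$. The asymptotic slope of a Lipschitz function $p$ is
\[
\slope(p):=\inf\Big\{m\ge0:\ \sup_{x,y}\big(|p(x)-p(y)|-m|x-y|\big)<\infty\Big\}.
\]
It vanishes if $p$ is bounded, or if $p'(x)\to0$ as $|x|\to\infty$, however slowly.

\begin{Theorem}\label{T:main}
Let $\bar u$ be a spectrally stable source, in the sense of Hypotheses~\ref{H:source} and~\ref{H:spec}. There are constants $\epsilon_0,\nu_*,C>0$ such that the solution of \eqref{RD}, \eqref{data} is global whenever $\epsilon\le\epsilon_0$. Moreover, there are shifts $a,b$ with $|a|+|b|\le C\epsilon$ and Lipschitz functions $\phi(\cdot,t)$ such that
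\[
\cE(t):=\|\phi_x(\cdot,t)\|+\big\|u(\cdot,t)-\bar u(\cdot+a,t+\phi(\cdot,t))\big\|
\]
and $u$ have the following properties.
\begin{enumerate}
\item $\cE(t)\le C\epsilon$ for all $t\ge0$.
\item $C^{-1}\slope(\phi_0)\le\liminf_{t\to\infty}\cE(t)\le\limsup_{t\to\infty}\cE(t)\le C\slope(\phi_0)$. In particular, $\cE(t)\to0$ if and only if $\slope(\phi_0)=0$.
\item If $H:=\|\phi_0\|$ is finite, of any size, then for all $t\ge0$
\[
\cE(t)\le\frac{C(H+\epsilon)\rme^{CH}}{\sqrt{1+t}},\qquad \|u(\cdot,t)-\bar u(\cdot,t)\|\le C(H+\epsilon).
\]
\item For $C\epsilon\le\nu\le\nu_*$, $t\ge0$ and $\pm x\ge0$,
\begin{equation}\label{cone}
|u(x,t)-\bar u(x+a,t+b)|\le\frac{C\epsilon}{\nu}\,\rme^{\nu(|x|-|c_\pm|t)+C\nu^2t}.
\end{equation}
For $C\slope(\phi_0)<\nu\le\nu_*$, the same bound holds with a prefactor that depends on $\nu$ and $u$.
\end{enumerate}
\end{Theorem}

Item 4 expresses wavenumber selection. The solution converges exponentially to one translate of the source in a cone whose edges move with speeds $c_\pm+\cO(\epsilon)$. If $\slope(\phi_0)=0$, it does so in every cone strictly inside $c_-t\le x\le c_+t$. For the qCGL equation we obtain the following statement, which is proved in \S\ref{S:CGL}.

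\begin{Corollary}\label{C:CGL}
Let $\As$ be a source of \eqref{qCGL} that satisfies the assumptions of \cite{BNSZ14}. Then Theorem~\ref{T:main} holds for all data $\rme^{\rmi\phi_0}\As(\cdot,0)+v_0$ with $\phi_0(0)=0$ and $\|\phi_0'\|+\|v_0\|\le\epsilon_0$, with $\rme^{\rmi\phi}\As(x+a,t)$ as the modulated source. In particular, if $\epsilon=\|A(\cdot,0)-\As(\cdot,0)\|\le\epsilon_0$, then
\[
\|A(\cdot,t)-\As(\cdot,t)\|\le C\epsilon,\qquad
\|\phi_x(\cdot,t)\|+\big\|A(\cdot,t)-\rme^{\rmi\phi(\cdot,t)}\As(\cdot+a,t)\big\|\le\frac{C\epsilon}{\sqrt{1+t}}.
\]
\end{Corollary}

Neither the decay rate nor the order $\epsilon$ of the correction to the cone can be improved.

\begin{Proposition}\label{P:sharp}
\emph{(a)} There are smooth, compactly supported perturbations of the source, arbitrarily small in $C^3$ and with fixed support, for which $\liminf_{t\to\infty}\sqrt t\,\cE(t)>0$ for every choice of $\phi$.

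\emph{(b)} Suppose that $\wnl''\ne0$ at the wave train at $+\infty$. Then for each small $\epsilon>0$ there are data \eqref{data} for which the supremum of the left-hand side of \eqref{cone} over $0\le x\le(c_+-\epsilon/C)t$ does not tend to zero.
\end{Proposition}

The proof of Theorem~\ref{T:main} rests on a result for wave trains, Theorem~\ref{T:wt}. It gives stability for all time under small wavenumber perturbations, which answers the question in \cite{AdR}. It also shows that an initial wavenumber offset is resolved on large scales by the viscosity solution of the eikonal equation. No convexity of $\wnl$ is needed.

As in \cite{BNSZ14,BNSZ18}, spectral stability is assumed and not verified. For Gaussian data, those papers also give a pointwise Gaussian envelope, which we do not reprove.

\subsection{Difficulties and a framework}\label{S:frame}

In the far field, the phase formally satisfies
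\[
\psi_t+c\psi_x=d\psi_{xx}-\tfrac12\wnl''\psi_x^2+\text{higher-order terms}.
\]
If the wavenumber has an offset, then $\psi_x$ does not decay, and viscous shocks may persist forever. The Cole-Hopf transformation, used in \cite{BNSZ12,BNSZ14,dR,dRvW}, removes the quadratic term, but the remaining terms are then not integrable in time. Without the higher-order terms, $\psi_x$ would be bounded by the maximum principle. The system \eqref{RD} has no such principle.

We recover one up to a bounded error. Suppose that the solution is locally within distance $M$ of a wave train, and let $\lambda$ be a small multiple of $\pm1/M$. The equation for $\rme^{\lambda\psi}$ contains the negative term $-d\lambda^2\rme^{\lambda\psi}\psi_x^2$. After averaging in space and adding a memory term, it absorbs all nonlinear errors. What remains is a third derivative, whose effect on the heat equation is integrable in time.

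We apply this to $\rme^{\lambda(\psi(x,t)-\psi(y,t))}$ on the half plane $x\ge y$, with $\psi$ measured relative to the neighboring wave trains of wavenumbers $k\pm\epsilon$. The outcome is
\[
|\psi(x,t)-\psi(y,t)|\le\epsilon|x-y|+CM
\]
for all time. Linear smoothing over a fixed long interval then improves the bound $M$ to $C\epsilon+M/2$.

The core is handled in a space with weight $\rme^{-\eta|x|}$, where the linearization has a spectral gap. It acts on each far field as an exponentially decaying force. In return, the far-field estimates make the nonlinearity exponentially small in the weighted space. No Green's function for the source and no gauge symmetry are needed.

Several ingredients are classical. Doubling the space variable to bound gradients of scalar equations goes back to Kruzhkov; see \cite{AC}. Exponential substitutions are a standard way to absorb quadratic gradient terms, and our memory term is a Lyapunov-Krasovskii functional. The view of the far field as a phase-mixing problem driven by the core appears in \cite{BNSZ18,ACdR}. Our contribution is to make a two-point comparison argument work for systems.

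\bigskip
\noindent{\bf Universal notation.} The constants in $C$ and $\cO(\cdot)$ do not depend on the solution, and a subscript indicates a further dependence. Convolutions are taken in $x$.

\section{Preliminaries}\label{S:prelim}

\subsection{Wave trains and sources}

Let $U(kx-\omega t)$ be a wave train with $k\ne0$ whose profile has minimal period $2\pi$. On $L^2(\R/2\pi\Z)$ define
\[
L(\nu):=D(k\partial_\theta+\nu)^2+\cd(k\partial_\theta+\nu)+\omega\partial_\theta+f'(U(\theta)).
\]
We call the wave train \emph{diffusively stable} if two conditions hold. First, zero is an algebraically simple eigenvalue of $L(0)$, and all other spectrum of $L(\rmi\xi)$, $|\xi|\le|k|/2$, has negative real part. Second, the eigenvalue of $L(\nu)$ near zero,
\[
\Lambda(\nu)=-c\nu+d\nu^2+d_3\nu^3+\cO(\nu^4),
\]
has $d>0$. The coefficients are real because $L(\nu)$ is real for real $\nu$.

By the implicit function theorem, such a wave train belongs to a smooth family $U(\cdot\,;k)$, $\omega=\wnl(k)$, of diffusively stable wave trains, and $c=\wnl'(k)$; see \cite{DSSS}. All constants in \S\ref{S:green}--\S\ref{S:comp} are uniform for $k$ near a given value $k_0$. Minimality of the period gives
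\begin{equation}\label{bilip}
\dist(\vartheta,2\pi\Z)\le C\|U(\cdot+\vartheta)-U\|.
\end{equation}

\begin{Hypothesis}\label{H:source}
The function $\bar u$ is a smooth, bounded, time-periodic solution of \eqref{RD}. There are diffusively stable wave trains $U_\pm(k_\pm x-\omega_\pm t)$, with $\omega_\pm\ne0$ and group velocities $c_-<0<c_+$, such that $q_\pm:=\bar u-U_\pm(k_\pm x-\omega_\pm t)$ satisfies $|q_\pm|+|\partial_tq_\pm|\le C\rme^{-\eta_0|x|}$ for $\pm x\ge0$ and some $\eta_0>0$.
\end{Hypothesis}

\begin{Hypothesis}\label{H:spec}
For some $\eta\in(0,\eta_0]$, consider the period map of the linearization about $\bar u$ on the space $X$ with norm $\|v\|_X=\|\rme^{-\eta|x|}v\|_{L^2}$. It has $1$ as an isolated eigenvalue of algebraic multiplicity two, with eigenspace spanned by $\bar u_x$ and $\bar u_t$. The rest of its spectrum lies in the open unit disk.
\end{Hypothesis}

These are the structural and spectral assumptions of \cite[\S2]{BNSZ18}. Let $\mathcal U(t,s)$ be the linearized evolution, and let $\Pi(t)$ be the spectral projection onto the span of $\bar u_x(\cdot,t)$ and $\bar u_t(\cdot,t)$. By Floquet theory \cite[\S7.2]{Henry}, there is $\sigma_0>0$ such that
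\begin{equation}\label{floquet}
\|\mathcal U(t,s)(1-\Pi(s))\|_{X\to X}\le C\rme^{-\sigma_0(t-s)}\quad(t\ge s),\qquad
\|\mathcal U(t,s)\Pi(s)\|_{X\to X}\le C\quad(t,s\in\R).
\end{equation}
The same bounds hold uniformly for the translates $\bar u^{\ba}(x,t):=\bar u(x+a,t+b)$, where $\ba=(a,b)$ and $|a|\le1$.

\subsection{Proof of Corollary~\ref{C:CGL}}\label{S:CGL}

We recall the setting of \cite[\S2]{BNSZ14}. The functions $r$ and $\varphi_x$ converge exponentially, with their derivatives, to $\pm r_0$ and $\pm k_0$. We have $1-2\gamma_1r_0^2>0$. The group velocities are $\pm c_{\rm g}$, where $c_{\rm g}=2k_0(\alpha-\beta_*)>0$ and $\beta_*=(\beta-2\gamma_2r_0^2)/(1-2\gamma_1r_0^2)$, and the coefficient $d$ is positive.

The spectral hypothesis concerns the autonomous operator $\mathcal L$ obtained by linearizing with $A=\As+\rme^{\rmi\varphi-\rmi\omega_0t}v$. Its spectrum in $L^2$ meets the closed right half plane only at zero. In $X$, for small $\eta$, it has exactly two eigenvalues in that half plane, counted with multiplicity, and both are zero.

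Multiplying $A$ by $\rme^{\rmi(\omega_0-1)t}$ turns \eqref{qCGL} into a real system \eqref{RD} in which the source has frequency one. Time translation then acts on the source as the gauge rotation. The limits of $\mathcal L$ at $\pm\infty$ have the symbols
\[
-\xi^2\begin{pmatrix}1&-\alpha\\ \alpha&1\end{pmatrix}\mp2\rmi\xi k_0\begin{pmatrix}\alpha&1\\-1&\alpha\end{pmatrix}-2r_0^2(1-2\gamma_1r_0^2)\begin{pmatrix}1&0\\ \beta_*&0\end{pmatrix},\qquad\xi\in\R .
\]
Their eigenvalues belong to the $L^2$-spectrum of $\mathcal L$. At $\xi=0$ they are zero and a negative number. For $\xi\ne0$ neither vanishes, because the imaginary part of the determinant is a nonzero multiple of $c_{\rm g}\xi$. Hence both have negative real part.

The spectrum of $L(\rmi\xi)$ consists of these eigenvalues at the points $\xi+jk_0$, $j\in\Z$, shifted by imaginary numbers that vanish for $j=0$. So the wave trains are diffusively stable, and Hypothesis~\ref{H:source} holds.

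Since the group velocities point outward, a small weight $\eta$ moves the essential spectrum of $\mathcal L$ into the open left half plane. The operator $\mathcal L$ is sectorial, and $\rme^{2\pi\mathcal L}$ is conjugate to the period map by a pointwise rotation. The spectral mapping theorem gives Hypothesis~\ref{H:spec}. \qed

\subsection{Short-time bounds}

We modify $f$ outside a large ball so that it has compact support. Bounded data then give global solutions. Our estimates keep $u$ close to the range of $\bar u$ or $U$, so the modification has no effect on the results.

The kernel of $\partial_t-D\partial_x^2-\cd\partial_x$ and $\sqrt t$ times its $x$-derivative are bounded by $C\cK_t$. Here $\cK_t$ is the kernel of a scalar operator $\partial_t-d_0\partial_x^2-\cd\partial_x$ with $d_0$ large. Iterating Duhamel's formula and using $\cK_t*\cK_s=\cK_{t+s}$ gives the following bound.

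\begin{Lemma}\label{L:short}
Let $v$ be a mild solution, of at most exponential growth, of $v_t=Dv_{xx}+\cd v_x+h$ with $|h|\le C|v|+|g|$. Then for $0<t\le T$,
\[
|v(t)|\le C_T\,\cK_t*|v(0)|+C_T\int_0^t\cK_{t-s}*|g(s)|\,\rmd s .
\]
If $g=0$, then also $|v_x(t)|\le C_Tt^{-1/2}\cK_t*|v(0)|$.
\end{Lemma}

The lemma applies in particular to the difference of any two solutions of \eqref{RD}.

\section{Temporal Green's function}\label{S:green}

In \S\ref{S:green}--\S\ref{S:far} we work near a diffusively stable wave train. Put
\[
\cH:=\partial_t+c\partial_x-d\partial_x^2,\qquad \rho_t(x):=\frac1{2\sqrt t}\,\rme^{-|x-ct|/\sqrt t}.
\]
Let $\Gamma_t$ be the kernel of $\cH$, and let $\hat\Gamma_t$ be the kernel obtained by replacing $d$ with $2d$. Then $|\partial_x^j\Gamma_t|\le C_jt^{-j/2}\hat\Gamma_t$ and $\hat\Gamma_t\le C\rho_t$.

Let $\Phi(\nu)=\sum_j\nu^j\Phi_j$ be an analytic eigenfunction of the transposed operator $L(\nu)^T$ for the eigenvalue $\Lambda(\nu)$. We choose the $\Phi_j$ real, with $\Phi_0\cdot U'$ of mean one. Bounds of the following type are well known \cite{Jung}. We include a proof because $D$ need not be symmetric.

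\begin{Proposition}\label{P:green}
Let $\mathcal G(x,t;y)$ be the Green's function of the linearization about $U(kx-\omega t+\vartheta)$. Put $\theta=kx-\omega t+\vartheta$ and $\theta'=ky+\vartheta$. There is $T_0\ge1$ such that for $t\ge T_0$,
\[
\big|\mathcal G(x,t;y)-\Gamma_t(x-y)U'(\theta)\Phi_0(\theta')^T\big|\le Ct^{-1/2}\rho_t(x-y).
\]
\end{Proposition}

\begin{proof}
Let $S_t(\nu;\theta,\theta')$ be the kernel of $\rme^{tL(\nu)}$ with respect to $\rmd\theta'/2\pi$. The linearized equation has the solutions $\rme^{\nu x}(\rme^{tL(\nu)}w)(\theta)$ for periodic $w$. Therefore
\[
\sum_{j\in\Z}\mathcal G(x,t;y+2\pi j/k)\,\rme^{\nu(y+2\pi j/k-x)}=\frac{|k|}{2\pi}S_t(\nu;\theta,\theta'),
\]
where the sum converges by Lemma~\ref{L:short}. For any real $\nu_r$ and $\nu=\nu_r+\rmi\xi$, it follows that
\[
\mathcal G(x,t;y)=\frac1{2\pi}\int_{-|k|/2}^{|k|/2}\rme^{\nu(x-y)}S_t(\nu;\theta,\theta')\,\rmd\xi .
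\]
Fix a small $\xi_0>0$. Diffusive stability, sectoriality and parabolic smoothing give $\sigma_1>0$ such that
\[
S_t=\mathbf 1_{\{|\xi|\le\xi_0\}}\rme^{\Lambda(\nu)t}\big(U'(\theta)\Phi_0(\theta')^T+\cO(\nu)\big)+\cO(\rme^{-\sigma_1t})
\]
uniformly for $t\ge1$ and small $\nu_r$. Choose $\nu_r=\pm t^{-1/2}$ with the sign opposite to that of $x-y-ct$. For $|\xi|\le\xi_0$,
\[
\big|\rme^{\Lambda(\nu)t}-\rme^{(-c\nu+d\nu^2)t}\big|+|\nu|\,\big|\rme^{\Lambda(\nu)t}\big|\le C(|\nu|^3t+|\nu|)\,\rme^{-c\nu_rt-d\xi^2t/2}.
\]
The integral of the right-hand side over $\xi$ is $\cO(t^{-1}\rme^{-c\nu_rt})$. Finally, $2\pi\Gamma_t(x)=\int_\R\rme^{\nu x+(-c\nu+d\nu^2)t}\rmd\xi$. The part $|\xi|>\xi_0$ of this integral and the term $\cO(\rme^{-\sigma_1t})$ both contribute $\cO(t^{-1}\rme^{\nu_r(x-y-ct)})$.
\end{proof}

From now until the end of \S\ref{S:far}, $u$ solves the forced system
\begin{equation}\label{forced}
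u_t=Du_{xx}+\cd u_x+f(u)+g(x,t)
\end{equation}
with bounded, uniformly continuous data. The force $g$ is bounded and continuous, and $|g|\le g_*$. Here $g_*$ is a constant multiple of $\rme^{\nu x-\sigma t}$ with $0\le\nu\le1$ and $0<\sigma\le1$. Fix $\ell_0=1+2\pi/|k_0|$ and define
\[
v^\vartheta(y,t):=u(y,t)-U(ky-\omega t+\vartheta),\qquad
w(x,t,\vartheta):=\sup_{|y-x|\le\ell_0}|v^\vartheta(y,t)|,\qquad E(x,t):=\min_\vartheta w(x,t,\vartheta).
\]
Thus $E$ is the local distance from $u$ to the translates of the wave train.

\begin{Lemma}\label{L:relax}
For $T\ge T_0$ and every $\vartheta\in\R$,
\[
E(\cdot,t+T)\le CT^{-1/2}\rho_T*|v^\vartheta(t)|+C_T\,\rho_T*|v^\vartheta(t)|^2+C_T\,g_*(\cdot,t).
\]
\end{Lemma}

\begin{proof}
Take $t=0$, write $v=v^\vartheta$, and let $|x'-x|\le\ell_0$. By Lemma~\ref{L:short}, removing $g$ changes $v(x',T)$ by at most $C_Tg_*(x,0)$. So assume that $g=0$. Lemma~\ref{L:short} and Jensen's inequality give $|v(s)|^2\le C_T\cK_s*|v(0)|^2$.

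Let $\tilde v$ solve the linearized equation with data $v(0)$. Applying Lemma~\ref{L:short} to $v-\tilde v$ gives
\[
|v-\tilde v|(x',T)\le C_T(\cK_T*|v(0)|^2)(x')\le C_T(\rho_T*|v(0)|^2)(x).
\]
Put $h=\Gamma_T*(\Phi_0\cdot v(0))$. Then $|h'|\le CT^{-1/2}\rho_T*|v(0)|$ and $h^2\le C\rho_T*|v(0)|^2$. By Proposition~\ref{P:green},
\[
\tilde v(x',T)=U'(kx'-\omega T+\vartheta)\,h(x)+\cO\big(T^{-1/2}(\rho_T*|v(0)|)(x)\big).
\]
Taylor's formula now gives the claimed bound for $w(x,T,\vartheta+h(x))$.
\end{proof}

\section{Asymptotic Ansatz}\label{S:ansatz}

In this section we assume that $E\le M_0$ on $\R\times[0,t_*]$, with $M_0$ small. We construct a phase whose equation has only quadratic errors and third derivatives on the right-hand side.

\begin{Proposition}\label{P:phase}
There are functions $\psi$ and $z$ on $\R\times[0,t_*]$, smooth in $x$ and $C^1$ in $t$, such that
\begin{gather}
w(x,t,\psi(x,t))\le CE(x,t),\qquad \dist(\psi(x,t)-\vartheta,2\pi\Z)\le Cw(x,t,\vartheta)\quad(\vartheta\in\R),\label{ph1}\\
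\cH\psi=d_3\psi_{xxx}+z_{xxx}+\cO(E^2+g_*),\qquad |\partial_x^j\psi_x|+|\partial_x^jz|\le CE\quad(0\le j\le3).\label{ph2}
\end{gather}
In particular, $|\psi_t|\le C(E+g_*)$.
\end{Proposition}

Next we smooth the phase on a large scale $\ell\ge1$. Let $\Psi$ and $Z$ be the convolutions of $\psi$ and $z$ with $\ell^{-1}\jmath(\cdot/\ell)$, where $\jmath\ge0$ is smooth, has mass one and is supported in $[-1,1]$. A bar over a scalar function denotes its average over $[x-\ell,x+\ell]$. By \eqref{ph2},
\begin{equation}\label{Psi}
\begin{gathered}
\cH\Psi=d_3\Psi_{xxx}+Z_{xxx}+\cO\big(\overline{E^2}+\overline{g_*}\big),\\
|\Psi-\psi|\le C\ell\bar E,\qquad |\partial_x^j\Psi_x|+|\partial_x^jZ|\le C_j\ell^{-j}\bar E\quad(j\ge0),
\end{gathered}
\end{equation}
with constants independent of $\ell$.

\begin{Proposition}\label{P:slave}
There are constants $C_1,C_2$ independent of $\ell$, and for each $\ell$ a time $T\ge\ell^2$, such that the following bounds hold if $M_0$ is small enough. For $0\le\tau\le t\le t_*$,
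\begin{align}
E(t+T)&\le\rho_T*\big(C_1|\Psi_x|+\tfrac18E\big)(t)+C_Tg_*(t),\label{slave}\\
|\Psi_x(t)|&\le|\partial_x\Gamma_\tau*\Psi(t-\tau)|
+C_2\int_0^\tau\hat\Gamma_s*\Big[\min(\ell^{-3},s^{-3/2})\bar E+s^{-1/2}\big(\overline{E^2}+\overline{g_*}\big)\Big](t-s)\,\rmd s.\label{duh}
\end{align}
\end{Proposition}

We fix $\ell$ so that
\begin{equation}\label{ell}
\ell\ge48C_1C_2,\qquad \ell\ge16C_1^2C_3/d,
\end{equation}
where $C_3$ is the $\ell$-independent constant in \eqref{step1} below. This also fixes $T$. Neither $\ell$ nor $T$ depends on $\sigma$. We will often use that
\begin{equation}\label{minint}
\int_0^\infty\min(\ell^{-3},s^{-3/2})\,\rmd s=3/\ell .
\end{equation}

\subsection{Proof of Proposition~\ref{P:phase}}

Let $\Lambda_3(\nu)=-c\nu+d\nu^2+d_3\nu^3$. The eigenvalue equation for $\Phi(\nu)$ gives smooth periodic functions $\Xi_j$ with
\begin{equation}\label{corr}
\big(L(\nu)^T-\Lambda_3(\nu)\big)\sum_{j=0}^3\nu^j\Phi_j=\sum_{j=4}^6\nu^j\Xi_j .
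\end{equation}
Write $L(\nu)=L_0+\nu L_1+\nu^2L_2$. Let $\vartheta$ be constant, and evaluate periodic functions at $\theta=kx-\omega t+\vartheta$. For any smooth periodic $\Theta$, the product rule gives, in the sense of distributions,
\begin{equation}\label{prod}
\partial_t(\Theta\cdot v^\vartheta)=\sum_{i=0}^2\partial_x^i\big((L_i^T\Theta)\cdot v^\vartheta\big)+\Theta\cdot\big(f(u)-f(U)-f'(U)v^\vartheta+g\big).
\end{equation}
Let $\chi\in C_c^\infty(-\ell_0,\ell_0)$ be a mollification of the normalized indicator function of an interval of length $2\pi/|k|$. Convolution with $\chi$ maps each $2\pi/|k|$-periodic function to its mean. Define
\[
F(x,t,\vartheta):=\sum_{j=0}^3\chi^{(j)}*(\Phi_j\cdot v^\vartheta),\qquad
J(x,t,\vartheta):=\sum_{j=4}^6\chi^{(j-3)}*(\Xi_j\cdot v^\vartheta).
\]
These functions are $C^1$ in $t$ and have bounded derivatives of all orders in $(x,\vartheta)$. By \eqref{corr} and \eqref{prod},
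\begin{equation}\label{Feq}
F_t=\Lambda_3(\partial_x)F+J_{xxx}+\cO(w^2+g_*).
\end{equation}
Since $\partial_\vartheta v^\vartheta=-U'$ is periodic and $\Phi_0\cdot U'$ has mean one, we have for each $j\ge0$
\begin{equation}\label{Fb}
|\partial_x^jF|+|\partial_x^jJ|+|\partial_x^j(F_\vartheta+1)|+|\partial_x^jJ_\vartheta|\le C_jw .
\end{equation}

Let $\vartheta_0$ minimize $w(x,t,\cdot)$. Then $w\le E+C|\vartheta-\vartheta_0|$, and by \eqref{bilip} also $\dist(\vartheta-\vartheta_0,2\pi\Z)\le Cw$. By \eqref{Fb}, $F(x,t,\cdot)$ therefore has exactly one zero modulo $2\pi$ in the set where $w$ is below a small fixed constant. This zero is $\vartheta_0+\cO(E)$. By the implicit function theorem it is smooth in $x$ and $C^1$ in $t$. Its lift to a real-valued function is $\psi$, and \eqref{ph1} follows.

Put $z=J(x,t,\psi(x,t))$. Differentiating $F(x,t,\psi)=0$ repeatedly and using \eqref{Fb} gives $\partial_x^j\psi=\cO(E)$ for $j\ge1$. Let $\tilde F$ be either $F+\vartheta$ or $J$. The chain rule gives
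\[
\partial_x^j\big[\tilde F(x,t,\psi(x,t))\big]=(\partial_x^j\tilde F)(x,t,\psi)+\cO(E^2)\qquad(j\ge1).
\]
Indeed, every other term contains either two derivatives of $\psi$, or one derivative of $\psi$ and a factor $\partial_x^i\tilde F_\vartheta=\cO(E)$. Hence $\partial_x^j\psi=\partial_x^jF+\cO(E^2)$ and $\partial_x^jz=\partial_x^jJ+\cO(E^2)$ at $\vartheta=\psi$. Finally, $\psi_t=-F_t/F_\vartheta=F_t+\cO(E^2+g_*)$, and \eqref{Feq} yields \eqref{ph2}. \qed

\subsection{Proof of Proposition~\ref{P:slave}}

Fix $x$ and apply Lemma~\ref{L:relax} with $\vartheta=\Psi(x-cT,t)$. By \eqref{ph1} and \eqref{Psi},
\[
|v^\vartheta(y,t)|\le C|\Psi(y,t)-\Psi(x-cT,t)|+C(E+\ell\bar E)(y,t).
\]
Lemma~\ref{L:conv}(i) then gives, for $T\ge\max(\ell^2,T_0)$,
\[
E(t+T)\le C_1\rho_T*|\Psi_x(t)|+(C\ell T^{-1/2}+C_TM_0)\,\rho_T*E(t)+C_Tg_*(t).
\]
Choosing $T$ large and then $M_0$ small proves \eqref{slave}.

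For \eqref{duh}, apply Duhamel's formula to \eqref{Psi} and differentiate in $x$. The linear terms contribute $\Gamma_s*\partial_x^3(d_3\Psi_x+Z_x)$. Placing the three derivatives on one factor or the other bounds this by $C\min(\ell^{-3},s^{-3/2})\hat\Gamma_s*\bar E$. \qed

\section{Comparison principles}\label{S:comp}

Let $E$ and $\psi$ refer to the wave train with wavenumber $k_0$. The phase relative to the wavenumber $k_0+m$ is essentially
\[
\psi^m(x,t):=\psi(x,t)-mx+\Omega(m)t,\qquad \Omega(m):=\wnl(k_0+m)-\wnl(k_0).
\]
The main result of this section is the following proposition. In it, $c$ and $d$ are evaluated at $k_0+m$.

\begin{Proposition}\label{P:comp}
For each $\sigma\in(0,1]$ there are $\delta\in(0,\frac12)$ and $M_0,C>0$, independent of $t_*$, with the following property. Let $0<M\le M_0$, $|m|\le M$ and $\lambda=\pm\delta/M$. Suppose that $E\le M$ and $|g|\le M\rme^{-\sigma t}$ on $\R\times[0,t_*]$.

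\emph{(a)} Let $B(x,t)=\sum_jB_j\rme^{\nu_j(x-ct)+2d\nu_j^2t}$ be a finite sum with $B_j>0$ and $\nu_j\in\R$. If $\rme^{\lambda\psi^m}\le B$ at $t=0$, then $\rme^{\lambda\psi^m}\le CB$ for $t\le t_*$.

\emph{(b)} If $\rme^{\lambda(\psi^m(x,0)-\psi^m(y,0))}\le\cA$ for all $x\ge y$, then for all $x\ge y$ and $t\le t_*$,
\[
\rme^{\lambda(\psi^m(x,t)-\psi^m(y,t))}\le C+C\cA\min\Big(1,\frac{1+x-y}{\sqrt{1+t}}\Big)^{1/4}.
\]
\end{Proposition}

By \eqref{ph1}, the function $u(y,t)$ is within $CM$ of
\[
U\big((k_0+m)y-\wnl(k_0+m)t+\psi^m(x,t);\,k_0+m\big)
\]
for $|y-x|\le\ell_0$. So the local distance to this wave train is at most $CM$. By \eqref{ph1} and continuity, its phase has a branch equal to $\psi^m+\cO(M)$.

For the rest of the section, $E$, $\Psi$, $Z$ and $\cH$ refer to the wavenumber $k_0+m$. Then $E\le CM$ and $\lambda(\Psi-\psi^m)=\cO(1)$, so it suffices to prove the proposition for $\Psi$. Put $V=\rme^{\lambda\Psi}$ and note that
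\begin{equation}\label{slow}
|V_x|+|V_t|\le C\delta V .
\end{equation}
If $t_*\le T$, the proposition follows from \eqref{slow}, as in the first lines of the proofs in \S\ref{S:proofcomp}. So assume that $t_*>T$.

\subsection{An approximate subsolution}

\begin{Lemma}\label{L:sub}
Let $\mu>0$ be small, let $\delta$ be small depending on $\mu$ and $\sigma$, and let $M_0$ be small depending on $\delta$. Then there are functions $W$ and $Y$ on $\R\times[T,t_*]$ such that
\[
\tfrac14V\le W\le2V,\qquad \cH W\le Y_{xxx},\qquad |\partial_x^jY|\le C\mu^jW\quad(0\le j\le3),
\]
where $C$ is independent of $\mu$ and $\delta$.
\end{Lemma}

\begin{proof}
\emph{Step 1: the equation for $V$.} We have $\cH V=\lambda V\cH\Psi-d\lambda^2V\Psi_x^2$, and
\begin{align*}
\lambda V\Psi_{xxx}&=V_{xxx}-V(3\lambda^2\Psi_x\Psi_{xx}+\lambda^3\Psi_x^3),\\
\lambda VZ_{xxx}&=(\lambda VZ)_{xxx}-\lambda(3V_xZ_{xx}+3V_{xx}Z_x+V_{xxx}Z).
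\end{align*}
We may assume that $|\lambda|E\le1/\ell$ and $|\lambda|\ge\ell$. Then \eqref{Psi} gives $|\partial_x^jV|\le C|\lambda|\ell^{1-j}\bar EV$ for $j=1,2,3$. Using $\bar E^2\le\overline{E^2}$, we find
\[
\cH V\le-d\lambda^2V\Psi_x^2+C\ell^{-1}\lambda^2V\,\overline{E^2}+(d_3V+\lambda VZ)_{xxx}+C\delta\rme^{-\sigma t}V,
\]
with $C$ independent of $\ell$.

Let $G(x)=\frac\mu\pi\sech(\mu x)$. This function has mass one and satisfies $|G^{(j)}|\le C_j\mu^jG$. Set
\[
P_1=\lambda^2G*(V\Psi_x^2),\qquad P_2=\lambda^2G*(VE^2),\qquad Y_0=G*(d_3V+\lambda VZ).
\]
Convolving with $G$ and using Lemma~\ref{L:conv}(ii) gives
\begin{equation}\label{step1}
\cH(G*V)\le-dP_1+C_3\ell^{-1}P_2+\partial_x^3Y_0+C\delta\rme^{-\sigma t}\,G*V .
\end{equation}

\emph{Step 2: absorbing $P_2$.} Squaring \eqref{slave} and using Jensen's inequality gives, for $t\ge T$,
\[
E(t)^2\le3\rho_T*\big(C_1^2\Psi_x^2+\tfrac1{64}E^2\big)(t-T)+CM^2\rme^{-\sigma t}.
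\]
Put $P=6C_1^2P_1+\frac18P_2$. By Lemma~\ref{L:conv}(ii),
\begin{equation}\label{delay}
P_2(t)\le P(t-T)+C\delta^2\rme^{-\sigma t}\,G*V(t).
\end{equation}
We introduce the memory term
\[
I(x,t)=\int_{t-T}^t\Big(2-\frac{t-s}T\Big)P(x,s)\,\rmd s .
\]
Its time derivative is $2P(t)-P(t-T)-T^{-1}\int_{t-T}^tP\,\rmd s$. Since $|P_x|+|P_{xx}|\le C\mu P$, the last integral absorbs $cI_x-dI_{xx}$ when $\mu$ is small. With \eqref{delay}, this gives
\[
\cH I\le2P(t)-P(t-T)\le12C_1^2P_1-\tfrac34P_2+C\delta^2\rme^{-\sigma t}\,G*V .
\]
Let $W_0=G*V+dI/(12C_1^2)$. The terms in $P_1$ cancel, and $P_2$ has the coefficient $C_3/\ell-d/(16C_1^2)$, which is nonpositive by \eqref{ell}. Therefore
\[
\cH W_0\le\partial_x^3Y_0+C\delta\rme^{-\sigma t}W_0 .
\]

\emph{Step 3: conclusion.} By \eqref{slow}, for $\delta\ll\mu$ we have $\frac12V\le G*V\le\frac32V$ and $0\le I\le C\delta^2V$. Hence $\frac12V\le W_0\le2V$. Also $|\partial_x^jY_0|\le C\mu^jW_0$, because $\lambda Z=\cO(1)$. Define $W$ and $Y$ by multiplying $W_0$ and $Y_0$ by $\exp(-C\delta\int_0^t\rme^{-\sigma s}\rmd s)$. This factor lies in $[\frac12,1]$ if $\delta\ll\sigma$.
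\end{proof}

\subsection{Proof of Proposition~\ref{P:comp}}\label{S:proofcomp}

\emph{Part (a).} We have $B(x,0)\le\rme^{c^2t/8d}B(x,t)$. With \eqref{slow}, this proves the claim for $t\le T$ and shows that $S:=\sup W/B$, taken over $\R\times[T,t_*]$, is finite.

Note that $\hat\Gamma_s*B(t-s)=B(t)$. Lemma~\ref{L:sub} and Duhamel's formula give
\[
W(t)\le\Gamma_{t-T}*W(T)+\int_0^{t-T}\Gamma_s*Y_{xxx}(t-s)\,\rmd s
\le\Big(C+CS\int_0^\infty\min(\mu^3,s^{-3/2})\,\rmd s\Big)B(t).
\]
Thus $S\le C+C\mu S$, and $S\le2C$ if $\mu$ is small.

\medskip
\emph{Part (b).} For $t\le T$ the claim follows from \eqref{slow}. Let $W^\pm,Y^\pm$ be given by Lemma~\ref{L:sub} for $\pm\lambda$, and put $\mathcal W(x,y,t)=W^+(x,t)W^-(y,t)$. This function is comparable to $\rme^{\lambda(\Psi(x,t)-\Psi(y,t))}$. With $\cH_2=\partial_t+c(\partial_x+\partial_y)-d(\partial_x^2+\partial_y^2)$, it satisfies
\[
\cH_2\mathcal W\le\partial_x^3\big(Y^+(x)W^-(y)\big)+\partial_y^3\big(W^+(x)Y^-(y)\big).
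\]
Write $s_+=\max(s,0)$, let $\erf$ be the standard error function, and define
\begin{equation}\label{barrier}
\mathcal B(x,y,t)=1+\cA\Big[\erf\frac{1+(x-y)_+}{\sqrt{8d(1+t)}}\Big]^{1/4}.
\end{equation}
On $x>y$ this is a concave function of a solution of $\cH_2h=0$, so $\cH_2\mathcal B\ge0$ there.

Let $S\ge1$ be the least constant such that $\mathcal W\le S\mathcal B$ for $x\ge y$ and $T\le t\le t_*$. It is finite by \eqref{slow}. On the strip $-1/\mu\le x-y\le0$, \eqref{slow} gives $\mathcal W\le4\rme^{C\delta/\mu}\le C$.

Choose a smooth cutoff $\zeta_0$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Put
\[
Y_1=\zeta_0(\mu(x-y))\,Y^+(x)W^-(y),\qquad Y_2=\zeta_0(\mu(x-y))\,W^+(x)Y^-(y).
\]
On the whole plane, $|\partial_x^jY_1|+|\partial_y^jY_2|\le C\mu^jS\mathcal B$ for $j=0,3$. Let $\mathcal X$ solve $\cH_2\mathcal X=\partial_x^3Y_1+\partial_y^3Y_2$ on $\R^2$, with $\mathcal X=0$ at $t=T$. By Lemma~\ref{L:conv}(iii),
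\[
|\mathcal X|\le CS\mathcal B\int_0^\infty\min(\mu^3,\tau^{-3/2})(1+\tau)^{1/4}\,\rmd\tau\le C\mu^{1/2}S\mathcal B .
\]

The difference $\mathcal W-\mathcal X$ is a bounded subsolution of $\cH_2$ on $x>y$. On the diagonal we have $\mathcal W\le4$, and at $t=T$ we have $\mathcal W\le C\cA\le C\mathcal B$. The maximum principle for $\cH_2$ gives $\mathcal W-\mathcal X\le(C+C\mu^{1/2}S)\mathcal B$. Hence $S\le C+C\mu^{1/2}S$, with $C$ independent of $\mu$.

We now fix $\mu$ small enough to absorb the last term here and in part (a), and then fix $\delta$ and $M_0$. This gives $S\le C$, which proves (b). \qed

\section{Stability analysis in the far field}\label{S:far}

In this section $E$, $\psi$, $c$ and $d$ again refer to the wavenumber $k_0$, and $\omega=\wnl(k_0)$.

\begin{Theorem}\label{T:wt}
Let $U(k_0x-\omega t)$ be diffusively stable. There is $\nu_0>0$, and for each $\sigma\in(0,1]$ there are $\epsilon_0,C>0$, such that the following holds. Let $u$ solve \eqref{forced} with uniformly continuous data and continuous $g$, where
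\[
u(x,0)=U(k_0x+\psi_0(x))+v_0(x),\qquad \|\psi_0'\|+\|v_0\|\le\epsilon\le\epsilon_0,\qquad |g|\le\epsilon\rme^{-\sigma t}.
\]
\begin{enumerate}
\item $\|E(t)\|\le C\epsilon$ for all $t\ge0$. Thus $\psi$ is defined for all time, with a branch satisfying $\|\psi(0)-\psi_0\|\le C\epsilon$, and
\[
|u-U(k_0x-\omega t+\psi)|+|\psi_x|\le CE.
\]
\item $\limsup_{t\to\infty}\|E(t)\|\le C\slope(\psi_0)$.
\item If $\|\psi_0\|\le H$, then $\|\psi(t)\|\le H+C\epsilon$ and $\|E(t)\|\le C(H+\epsilon)\rme^{CH}(1+t)^{-1/2}$.
\item Suppose that $\psi_0$, $v_0$ and $g$ vanish for $x\le0$. Let $C\epsilon\le\nu\le\nu_0$, $0\le c'\le c-3d\nu$ and $2\nu c'\le\sigma$. Then
\[
|\psi|+|u-U(k_0x-\omega t)|\le C\epsilon\nu^{-1}\rme^{\nu(x-c't)}.
\]
If $C\epsilon\le\nu$ is replaced by $C\slope(\psi_0)<\nu$, the bound holds with a prefactor depending on $\nu$ and $u$.
\item Suppose that $\psi_0(x)/x\to m_\pm$ as $x\to\pm\infty$. Then $\psi(Rx,Rt)/R$ converges locally uniformly as $R\to\infty$ to the viscosity solution of
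\begin{equation}\label{eik}
\partial_t\psi_\infty+\Omega(\partial_x\psi_\infty)=0,\qquad \psi_\infty(x,0)=m_\pm x\quad(\pm x\ge0).
\end{equation}
\end{enumerate}
\end{Theorem}

\subsection{Uniform bounds}

We first record a consequence of Lemma~\ref{L:relax}. Suppose that $0\le m\le M\le M_0$, and that at some time $t$
\begin{equation}\label{lip}
\|E(t)\|\le M,\qquad |\psi(x,t)-\psi(y,t)|\le C(m|x-y|+M)\quad\text{for all }x,y.
\end{equation}
Apply the lemma with a time $T'$ and $\vartheta=\psi(x-cT',t)$. Since $|v^\vartheta(y,t)|\le C(m|y-x+cT'|+M)$, we get
\[
\|E(t+T')\|\le Cm+\big(C/\sqrt{T'}+C_{T'}M\big)M+C_{T'}\epsilon\rme^{-\sigma t}.
\]
Fix $T'$ large and then decrease $M_0$. Then \eqref{lip} implies
\begin{equation}\label{improve}
\|E(t+T')\|\le C(m+\epsilon\rme^{-\sigma t})+M/2 .
\end{equation}

\begin{proof}[Proof of item 1]
For each $x$ we have $|v^{\psi_0(x)}(y,0)|\le C\epsilon(1+|y-x|)$. Lemma~\ref{L:short} gives $\|E(t)\|\le C\epsilon$ for $t\le T'$, and \eqref{ph1} gives a branch with $\|\psi(0)-\psi_0\|\le C\epsilon$.

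Let $M=K\epsilon$ with $K$ large, and suppose that $E\le M$ on $[0,t_*]$, where $t_*\ge T'$. Apply Proposition~\ref{P:comp}(b) with $(m,\lambda)=\pm(\epsilon,\delta/M)$. In both cases we can take $\cA=\rme^{C\delta\epsilon/M}\le C$. We obtain
\[
|\psi(x,t)-\psi(y,t)|\le\epsilon|x-y|+CM\qquad(t\le t_*),
\]
with $C$ independent of $K$. By \eqref{improve}, $\|E(t+T')\|\le C\epsilon+M/2$. This is at most $M$ once $K$ is fixed large enough. Hence $E\le M$ on $[0,t_*+T']$, and the claim follows by induction.
\end{proof}

\begin{proof}[Proof of item 2]
Let $E_\infty=\limsup\|E(t)\|$. It suffices to show that $E_\infty\le Cm$ whenever $\slope(\psi_0)<m<E_\infty$. Take $M$ slightly larger than $E_\infty$. Restart at a time $t_0$ after which $E\le M$ and $|g|\le M\rme^{-\sigma(t-t_0)}$.

The function $\psi(t_0)-\psi_0$ is bounded. So Proposition~\ref{P:comp}(b) applies to $\pm(m,\delta/M)$ with some finite $\cA$. For large $t$ the term containing $\cA$ is at most $C$ on $|x-y|\le M/m$, and there $|\psi(x,t)-\psi(y,t)|\le CM$. Subdividing longer intervals gives \eqref{lip}. By \eqref{improve}, $E_\infty\le Cm+M/2$. Now let $M\downarrow E_\infty$.
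\end{proof}

\subsection{Decay estimates}

\begin{proof}[Proof of item 3]
The bound on $\psi$ is Proposition~\ref{P:comp}(a) with $m=0$, $M=K\epsilon$ and constant $B$.

Let $M_1$ be a small constant, to be fixed below, and assume that $K\epsilon_0\le M_1$. Put $M=\min(M_1,H+K\epsilon)$. Proposition~\ref{P:comp}(b) applies with $m=0$, both signs of $\lambda$, and
\[
\cA=\rme^{\delta(2H+C\epsilon)/M}\le C\rme^{2H/M_1}.
\]
Set $\varkappa=\cA^{-8}/4$. For $t\ge1/\varkappa$ we obtain $|\psi(x,t)-\psi(y,t)|\le CM$ whenever $|x-y|\le\sqrt{\varkappa t}$. Therefore
\[
|\Psi(x,t)-\Psi(y,t)|\le CM\big(1+|x-y|/\sqrt{\varkappa t}\big)\quad\text{for all }x,y .
\]

Let $t\ge t_1:=\max(T,2/\varkappa)$ and $\tau=\varkappa t\le t/4$. The last bound, at time $t-\tau$, gives $\|\partial_x\Gamma_\tau*\Psi(t-\tau)\|\le CM/\sqrt\tau$. Let $E_*$ be the supremum of $\|E\|$ over $[t-\tau,t]$. Combining \eqref{slave}--\eqref{minint} yields
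\begin{equation}\label{rec}
\|E(t+T)\|\le CM/\sqrt\tau+\big(\tfrac14+C\sqrt\tau E_*\big)E_*+C\epsilon\rme^{-3\sigma t/4},
\end{equation}
with $C$ independent of $M_1$ and $\varkappa$.

We claim that $\|E(t)\|\le K'h(t)$ for a constant $K'$, where $h(t)=M(\varkappa(1+t))^{-1/2}$. For $t\le t_1+T$ this holds if $K'\ge\sqrt{3+2T}$, because $E\le M$. Suppose it holds up to a time $t\ge t_1$. Then $\sqrt\tau E_*\le2K'M$ and $E_*\le2K'h(t+T)$, so \eqref{rec} gives
\[
\|E(t+T)\|\le\big[C+K'\big(\tfrac12+CK'M_1\big)\big]h(t+T).
\]
The bracket is at most $K'$ if we choose $K'$ large and then $M_1$ small. This proves the claim. Item 3 follows because $\varkappa^{-1/2}=2\cA^4\le C\rme^{CH}$.
\end{proof}

\begin{proof}[Proof of item 4]
Take $\nu_0=1/(2\sqrt T)$, so that $\nu\ell\le\frac12$. Put $B=\rme^{\nu(x-c't)}$ and $g_*=\epsilon\rme^{\nu x-\sigma t}$. Direct computation gives
\[
\hat\Gamma_s*B(t-s)\le\rme^{-d\nu^2s}B(t),\qquad \rho_T*B(t)\le2B(t+T),\qquad \bar B\le2B,\qquad g_*\le\epsilon\rme^{-\sigma t/2}B .
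\]
By Lemma~\ref{L:short}, $|u-U(k_0x-\omega t)|\le C_t\,\epsilon\rme^{x}$, where $C_t$ is locally bounded in $t$. Together with item 1, this shows that $S:=\sup E/B$ over $\R\times[0,t_*]$ is finite, and that $E\le C\epsilon B$ for $t\le T$. By \eqref{ph1} and continuity in $t$, it also shows that $\psi(x,t)\to0$ as $x\to-\infty$.

We use \eqref{duh} with $\tau=t$. Since $|\Psi_x(0)|\le C\epsilon B(0)$, we obtain
\[
|\Psi_x(t)|\le\big(C\epsilon+6C_2S/\ell+CS\,\omega_\nu(t)\big)B(t),\qquad
\omega_\nu(t):=\int_0^ts^{-1/2}\rme^{-d\nu^2s}\|E(t-s)\|\,\rmd s .
\]
Inserting this into \eqref{slave} and using \eqref{ell} gives
\begin{equation}\label{wrec}
E(t+T)\le\Big(C\epsilon+\big(\tfrac12+C\omega_\nu(t)\big)S\Big)B(t+T)\qquad(t\le t_*).
\end{equation}
By item 1, $\omega_\nu\le C\epsilon/\nu$. If $\nu/\epsilon$ is large enough, we conclude that $S\le C\epsilon+\frac34S$, so $E\le C\epsilon B$ for all time. Integrating $|\psi_x|\le CE$ from $-\infty$ and using \eqref{ph1} gives the stated bound.

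By item 2, $\limsup_{t\to\infty}\omega_\nu(t)\le C\slope(\psi_0)/\nu$. Under the weaker condition on $\nu$, the factor of $S$ in \eqref{wrec} is therefore at most $\frac34$ for all large $t$. Since $E/B$ is bounded on bounded time intervals, $S$ is again bounded independently of $t_*$.
\end{proof}

\subsection{The eikonal limit}

\begin{proof}[Proof of item 5]
We extend $\Omega$ from a neighborhood of zero to a Lipschitz function on $\R$. The problem \eqref{eik} then has at most one Lipschitz viscosity solution \cite{CL,Ishii}. The rescaled phases are uniformly Lipschitz in $(x,t)$, so it suffices to show that each subsequential limit $\psi_\infty$ is a viscosity solution. It clearly has the right initial data. We argue as for monotone approximation schemes \cite{BS}.

Let $M=C\epsilon$ be an upper bound for $\epsilon$, $E$ and $|\psi_x|$, and put $\lambda=\delta/M$. Suppose that a $C^1$ function touches $\psi_\infty$ from above at $(x_0,t_0)$, with $t_0>0$ and gradient $(m,m')$. Then $|m|\le M$. Assume for contradiction that $\gamma:=m'+\Omega(m)>0$.

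Let $s_0=|c|+2d$, evaluated at $k_0+m$. For a fixed small $h>0$ and all large $R$ in the subsequence,
\[
\psi^m(x,R(t_0-h))\le N:=\psi^m(Rx_0,Rt_0)-\gamma Rh/4\qquad\text{for }|x-Rx_0|\le s_0Rh .
\]
Since $|\lambda\psi_x^m|\le2\delta\le1$, it follows that for all $x$,
\[
\rme^{\lambda(\psi^m(x,R(t_0-h))-N)}\le1+\sum_\pm\rme^{\pm(x-Rx_0)-s_0Rh}.
\]
Apply Proposition~\ref{P:comp}(a) over a time interval of length $Rh$ and evaluate at $x=Rx_0$. This gives $\rme^{\lambda\gamma Rh/4}\le3C$, which fails for large $R$. So $\psi_\infty$ is a subsolution. The same argument with $\lambda=-\delta/M$ shows that it is a supersolution.
\end{proof}

\section{Stability analysis of the source}\label{S:source}

Let $u$ solve \eqref{RD}, \eqref{data}. For each fixed $x$, compare $u$ with the solution $\bar u(\cdot,t+\phi_0(x))$. Lemma~\ref{L:short} gives
\begin{equation}\label{layer}
|u(x,t)-\bar u(x,t+\phi_0(x))|\le C\epsilon\qquad(0\le t\le1).
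\end{equation}
Put $c_1=\frac12\min|c_\pm|$, and let $d_\pm$ be the diffusion coefficients of the two wave trains. Fix $\nu_1>0$, no larger than the constants $\nu_0$ of both wave trains, such that
\[
3d_\pm\nu_1\le c_1,\qquad 2\nu_1<\eta,\qquad \sigma:=2\nu_1c_1<\min(1,\sigma_0).
\]

\subsection{Bounds on the nonlinear terms}

Let $\zeta_+$ be smooth, equal to $0$ for $x\le0$ and to $1$ for $x\ge1$, and let $\zeta_-(x)=\zeta_+(-x)$. For $\ba=(a,b)$ define
\[
v=u-\bar u^{\ba},\qquad U_\pm^{\ba}=U_\pm\big(k_\pm(x+a)-\omega_\pm(t+b)\big),\qquad u^\pm=U^{\ba}_\pm+\zeta_\pm v .
\]

\begin{Lemma}\label{L:glue}
Let $\epsilon_1$ be small. Suppose that $\epsilon+|\ba|\le\epsilon_1$ and that $\|v(t)\|_X\le\epsilon_1\rme^{-\sigma t}$ for $0\le t\le t_*$.

For $1\le t\le t_*$, the function $u^+$ agrees with a solution as in Theorem~\ref{T:wt}, started at $t=1$, with $C\epsilon_1$ in place of $\epsilon$ and $\psi_0(x)=-\omega_+\phi_0(x_+)$. The data $\psi_0$, $v_0$, $g$ of that solution vanish for $x\le0$. The analogous statement holds for $u^-$ after reflection in $x$. Moreover,
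\begin{equation}\label{quad}
\big\||v(t)|^2\big\|_X\le C\epsilon_1^2\rme^{-\sigma t}\qquad(0\le t\le t_*).
\end{equation}
\end{Lemma}

\begin{proof}
For $t\ge1$, Lemma~\ref{L:short} gives
\begin{equation}\label{smooth}
|v|+|v_x|\le C\rme^{\eta|x|}\|v(t-1)\|_X\le C\epsilon_1\rme^{\eta|x|-\sigma t}.
\end{equation}
The function $u^+$ solves \eqref{forced} with
\[
g=-2\zeta_+'Dv_x-\zeta_+''Dv-\cd\zeta_+'v+\zeta_+\big[f(\bar u^{\ba}+v)-f(\bar u^{\ba})\big]-\big[f(U_+^{\ba}+\zeta_+v)-f(U_+^{\ba})\big].
\]
This force vanishes for $x\le0$. For $x\ge1$ it is bounded by $C|\bar u^{\ba}-U_+^{\ba}||v|\le C\rme^{-\eta_0x}|v|$. So $|g|\le C\epsilon_1\rme^{-\sigma t}$ by \eqref{smooth}. For $t>t_*$ we continue it as $g(x,t_*)\rme^{-\sigma(t-t_*)}$.

Now let $t=1$ and $x\ge1$. By \eqref{layer} and Hypothesis~\ref{H:source},
\begin{align*}
u^+={}&U_+\big(k_+(x+a)-\omega_+(1+b)+\psi_0(x)\big)\\
&+q_+(x+a,1+b+\phi_0(x))-q_+(x+a,1+b)+\cO(\epsilon_1).
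\end{align*}
The difference of the $q_+$ terms is at most $C\rme^{-\eta_0x}\epsilon x\le C\epsilon$. On $[0,1]$, both $v$ and $\psi_0$ are $\cO(\epsilon_1)$. So the data have the required form.

Item 4 of Theorem~\ref{T:wt}, with $\nu=\nu_1$ and $c'=c_1$, gives
\[
|v(x,t)|\le C\epsilon_1\rme^{\nu_1(|x|-c_1t)}
\]
for $|x|\ge1$ and $t\ge1$. This bound holds for $|x|\le1$ by \eqref{smooth}, and for $t\le1$ by \eqref{layer}. Since $2\nu_1<\eta$, \eqref{quad} follows.
\end{proof}

\subsection{Convergence of the core}

\begin{Proposition}\label{P:core}
If $\epsilon$ is small, there is $\ba$ with $|\ba|\le C\epsilon$ such that $\|u(t)-\bar u^{\ba}(t)\|_X\le C\epsilon\rme^{-\sigma t}$ for all $t\ge0$.
\end{Proposition}

\begin{proof}
Write $v_N=u-\bar u^{\ba_N}$. For a large constant $K$, we construct $\ba_0=0,\ba_1,\ba_2,\dots$ such that
\begin{equation}\label{ind}
\|v_N(t)\|_X\le K\epsilon\rme^{-\sigma t}\quad(0\le t\le N),\qquad |\ba_{N+1}-\ba_N|\le CK\epsilon\rme^{-\sigma N}.
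\end{equation}
All constants $C$ in this proof are independent of $K$ and $N$. The first bound holds for $N=0$, because $|u(x,0)-\bar u(x,0)|\le C\epsilon(1+|x|)$.

Suppose that $\ba_0,\dots,\ba_N$ have been found. Then $|\ba_N|\le CK\epsilon$. By Lemma~\ref{L:short}, $\|v_N(t)\|_X\le CK\epsilon\rme^{-\sigma t}$ on $[0,N+1]$. Let $\mathcal U$ and $\Pi$ belong to $\bar u^{\ba_N}$. Then $v_N$ solves the linearized equation with an inhomogeneity $\mathcal N=\cO(|v_N|^2)$. By \eqref{quad},
\[
\|\mathcal N(t)\|_X\le CK^2\epsilon^2\rme^{-\sigma t}\qquad(0\le t\le N+1).
\]

Let $\nabla=(\partial_x,\partial_t)$. Choose $\mathbf h\in\R^2$ so that $\tilde v:=v_N-\mathbf h\cdot\nabla\bar u^{\ba_N}$ satisfies $\Pi\tilde v=0$ at $t=N+1$. Then $|\mathbf h|\le CK\epsilon\rme^{-\sigma N}$. The function $\tilde v$ solves the same inhomogeneous equation as $v_N$, so
\[
\tilde v(t)=\mathcal U(t,0)(1-\Pi)v_N(0)+\int_0^t\mathcal U(t,s)(1-\Pi)\mathcal N(s)\,\rmd s-\int_t^{N+1}\mathcal U(t,s)\Pi\mathcal N(s)\,\rmd s .
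\]
At $t=0$ we have $v_N=u-\bar u-\ba_N\cdot\nabla\bar u^{\ba_N}+\cO(|\ba_N|^2)$, and $1-\Pi$ annihilates the term linear in $\ba_N$. Hence $\|(1-\Pi)v_N(0)\|_X\le C(\epsilon+K^2\epsilon^2)$. By \eqref{floquet},
\[
\|\tilde v(t)\|_X\le C(\epsilon+K^2\epsilon^2)\rme^{-\sigma t}\qquad(0\le t\le N+1).
\]

Set $\ba_{N+1}=\ba_N+\mathbf h$. Then $v_{N+1}=\tilde v+\cO(|\mathbf h|^2)$ obeys the same bound. This gives \eqref{ind} for $N+1$ if $K$ is large and $K^2\epsilon\le1$. The limit $\ba=\lim\ba_N$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

Take $\ba$ from Proposition~\ref{P:core}. Lemma~\ref{L:glue} applies with $t_*=\infty$ and $\epsilon_1=C\epsilon$. Let $E^\pm$ and $\psi^\pm$ be the local distances and phases of $u^\pm$ relative to $U_\pm^{\ba}$. Set $\phi=\phi_0$ for $t<1$, where \eqref{layer} gives all the claimed bounds, and
\[
\phi=b-\psi^+/\omega_+-\psi^-/\omega_-\qquad(t\ge1).
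\]
By item 4 of Theorem~\ref{T:wt}, $|\psi^\pm|\le C\epsilon\rme^{\pm\nu_1x-\sigma t/2}$. For $x\ge1$ we have $u=u^++q_+(x+a,t+b)$, and therefore
\[
|u-\bar u(x+a,t+\phi)|\le CE^++C|\psi^-|+C\rme^{-\eta_0x}|\psi^+|\le CE^++C\epsilon\rme^{-\sigma t/2}.
\]
The region $x\le-1$ is symmetric. For $|x|\le1$, both $v$ and $\psi^\pm$ are $\cO(\epsilon\rme^{-\sigma t/2})$. Since $|\psi_x^\pm|\le CE^\pm$, we obtain
\[
\cE(t)\le C\big(\|E^+(t)\|+\|E^-(t)\|+\epsilon\rme^{-\sigma t/2}\big).
\]
Item 1, item 3 and the upper bound in item 2 now follow from the corresponding items of Theorem~\ref{T:wt}.

For item 4, put $\nu_*=\nu_1c_1/\max|c_\pm|$. Apply item 4 of Theorem~\ref{T:wt} with $c'=|c_\pm|-3d_\pm\nu$ for $\pm x\ge1$, and use \eqref{smooth} for $|x|\le1$.

It remains to prove the lower bound in item 2. For any choice of $\phi$ in the definition of $\cE$, Hypothesis~\ref{H:source} gives
\begin{equation}\label{lower}
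|\psi_x^\pm(x,t)|\le CE^\pm(x,t)\le C\cE(t)+C\rme^{-\eta_0|x|}\qquad(\pm x\ge\ell_0+1,\ t\ge1).
\end{equation}
The function $\psi^\pm(\cdot,t)+\omega_\pm\phi_0$ is bounded on $\pm x\ge0$, because $\psi_t^\pm$ is bounded. Integrating \eqref{lower} in $x$ therefore gives $\slope(\phi_0)\le C\cE(t)$. \qed

\subsection{Proof of Proposition~\ref{P:sharp}}

(a) Let $\chi_0$ be smooth and supported in $[-1,1]$, with $0\le\chi_0\le1=\chi_0(0)$. Take $v_0=0$ and $\phi_0(x)=\Delta(1-\chi_0(x/R))$, with $R$ large and $\Delta>0$ small. Then $u(\cdot,0)-\bar u(\cdot,\Delta)$ is supported in $[-R,R]$ and is $\cO(\Delta)$ in $C^3$, while $\epsilon=\|\chi_0'\|\Delta/R$.

Apply Proposition~\ref{P:comp}(a) to $u^+$ with $m=0$ and $M=C\epsilon$. For every $\nu\in[0,1]$, at the initial time,
\[
\rme^{|\lambda\psi^+|}\le C+C_R\rme^{\nu x},\qquad \rme^{|\lambda(\psi^++\omega_+\Delta)|}\le C+C_R\rme^{-\nu x}.
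\]
Given a large $t$, choose $\nu=t^{-1/2}$. We find a constant $C_R'$ such that
\[
|\psi^+|\le C\epsilon\ \text{ at }x=c_+t-C_R'\sqrt t,\qquad |\psi^++\omega_+\Delta|\le C\epsilon\ \text{ at }x=c_+t+C_R'\sqrt t .
\]
Fix $R$ so large that $4C\epsilon\le|\omega_+|\Delta$. Then $|\psi_x^+|\ge|\omega_+|\Delta/(4C_R'\sqrt t)$ somewhere between these two points. The claim follows from \eqref{lower}.

(b) Take $v_0=0$ and $\phi_0(x)=-mx_+/\omega_+$, where $|m|=|\omega_+|\epsilon$ and $m\,\wnl''(k_+)<0$. The viscosity solution of \eqref{eik} is the shock $m(x-st)_+$, with speed
\[
s=\frac{\Omega(m)}m=c_+-\tfrac12|m\,\wnl''(k_+)|+\cO(m^2).
\]
Let $s'=(s+c_+)/2$, so that $s'\le c_+-\epsilon/C$. By item 5 of Theorem~\ref{T:wt}, $|\psi^+(s't,t)|\to\infty$, whereas $\psi^+\to0$ locally uniformly in $x$. So for large $t$ we have $|\psi^+|=\pi$ at some point of $[\ell_0+1,s't]$. By \eqref{ph1}, $|u-\bar u^{\ba}|=|u^+-U_+^{\ba}|\ge1/C$ somewhere within distance $\ell_0$ of that point. \qed

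\appendix
\section{Convolution estimates}

\begin{Lemma}\label{L:conv}
\emph{(i)} Let $p$ be Lipschitz and $j\in\{1,2\}$. Then
\[
\big(\rho_T*|p-p(x-cT)|^j\big)(x)\le(j\sqrt T)^j\big(\rho_T*|p'|^j\big)(x).
\]
If $h\ge0$ and $\ell\le\sqrt T$, then $\rho_T*\bar h\le3\rho_T*h$.

\emph{(ii)} Let $V>0$ satisfy \eqref{slow}, and let $G(x)=\frac\mu\pi\sech(\mu x)$. Let $\varrho$ be $\rho_T$ or $\frac1{2\ell}\mathbf 1_{[-\ell,\ell]}$. If $\mu$ and $\delta$ are small, then for $h\ge0$ and $|t-s|\le T$,
\[
G*\big(V(t)\,(\varrho*h)\big)\le2\,G*\big(V(s)h\big).
\]

\emph{(iii)} For $0<\tau\le t$, the function \eqref{barrier} satisfies
\[
\iint\hat\Gamma_\tau(x-x')\hat\Gamma_\tau(y-y')\mathcal B(x',y',t-\tau)\,\rmd x'\rmd y'\le C(1+\tau)^{1/4}\mathcal B(x,y,t),
\]
with $C$ independent of $\cA$.
\end{Lemma}

\begin{proof}
(i) Let $h$ be Lipschitz with $h(0)=0$. Integration by parts gives
\[
\int_0^\infty|h|^j\rme^{-y/\sqrt T}\rmd y\le j\sqrt T\int_0^\infty|h|^{j-1}|h'|\rme^{-y/\sqrt T}\rmd y.
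\]
Apply this on both sides of $x-cT$ and use H\"older's inequality. The second claim holds because $\rho_T(x+y)\le\rme\,\rho_T(x)$ for $|y|\le\sqrt T$.

(ii) We have $G(x-z)\le\rme^{\mu|z|}G(x)$ and $V(y+z,t)\le\rme^{C\delta(|z|+T)}V(y,s)$. By Fubini's theorem, the inequality holds with the factor $\rme^{C\delta T}\int\varrho(z)\rme^{(\mu+C\delta)|z|}\rmd z$ in place of $2$. This factor tends to one as $\mu,\delta\to0$.

(iii) By concavity, $\erf(\gamma z)\le\gamma\erf(z)$ for $\gamma\ge1$ and $z\ge0$. Hence
\[
\mathcal B(x',y',t-\tau)\le\big(1+|(x-x')-(y-y')|\big)^{1/4}(1+\tau)^{1/8}\mathcal B(x,y,t).
\]
Under the two kernels, $(x-x')-(y-y')$ is a centered Gaussian with variance $8d\tau$. Integration therefore contributes a factor of at most $C(1+\tau)^{1/8}$.
\end{proof}

\end{document}
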